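\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[bookmarks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\sym}[1]{\mathfrak{S}_{#1}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\vv}{\mathrm{v}}
\newcommand{\tM}{\widetilde{M}}

\title{The vertices of Specht modules in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
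We determine the vertices of all Specht modules of symmetric groups over a field of odd characteristic $p$. They are Sylow $p$-subgroups of Young subgroups. The Young subgroup is given by a recursive rule on the connected components of the skew diagram that remains when the $p$-core is deleted from the partition. In particular, every Specht module with empty $p$-core has the Sylow $p$-subgroups as its vertices. We also classify the Specht modules with abelian vertices.
\end{abstract}
\maketitle
\noindent\textbf{Keywords.} Vertex; Symmetric group; Specht module; Ribbon tableau\ \ \textbf{MSC.} 20C30, 20C20, 20G10

\section{Introduction}
Let $\F$ be an algebraically closed field of characteristic $p>0$. Green \cite{Green} attached two local invariants, a vertex and a source, to each indecomposable module of a finite group over $\F$. The vertex has to be found first, since the source and the Green correspondent are defined in terms of it. For the symmetric group $\sym n$, the vertices of Young modules and of signed Young modules were found in \cite{Grabmeier} and \cite{Donkin}. The corresponding problem for the Specht modules $S^\lambda$, which are all indecomposable when $p$ is odd, has remained open.

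Its study goes back to Murphy and Peel \cite{MP}, who considered hook partitions. Wildon treated the hooks with $p\nmid n$ and classified the Specht modules with cyclic vertices \cite{W1}. He later gave a general lower bound and settled $(n-2,2)$ for odd $p$ \cite{W2}. The bound was improved by Giannelli \cite{Gi}. Lim \cite{Lim} found the vertices of $S^{(p^p)}$ for odd $p$. He also raised the problem of classifying the Specht modules with abelian vertices, and showed that their partitions are $p^2$-cores. Further hooks were handled in \cite{GLW}, and the simple Specht modules in \cite{DL}. Our starting point is Jiang's paper \cite{Jiang} on trivial source Specht modules, where the case of $2$-weight $2$ is settled by going through all the groups that could occur as vertices.

We solve the problem for every partition and every odd prime. Let $\lambda\vdash n$ have $p$-core $\rho$. If $\theta$ is a connected component of the skew diagram $\lambda/\rho$, then $\rho\cup\theta$ is a partition with $p$-core $\rho$. Call $\theta$ \emph{uniform} if the $p$-quotient of $\rho\cup\theta$ has only one non-empty component, denoted by $q(\theta)$, and the rim $p$-hooks removed in passing from $\rho\cup\theta$ to $\rho$ all have the same leg length. Define a partition $\vv(\lambda)$ of $n$ recursively, by taking
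\begin{itemize}
\item $|\rho|$ parts equal to $1$;
\item one part $|\theta|$ for each non-uniform component $\theta$ of $\lambda/\rho$;
\item the parts of $\vv(q(\theta))$, multiplied by $p$, for each uniform component $\theta$.
\end{itemize}

\begin{thmx}\label{T;A}
Let $p>2$ and $\lambda\vdash n$. The vertices of $S^\lambda$ are the $\sym n$-conjugates of the Sylow $p$-subgroups of the Young subgroup $\sym{\vv(\lambda)}$.
\end{thmx}

We single out two consequences. The second answers Lim's question in odd characteristic.

\begin{thmx}\label{T;B}
Let $p>2$ and let $\lambda\vdash n$ have empty $p$-core. The vertices of $S^\lambda$ are the Sylow $p$-subgroups of $\sym n$.
\end{thmx}

\begin{thmx}\label{T;C}
Let $p>2$ and let $\lambda$ have $p$-core $\rho$. Then $S^\lambda$ has abelian vertices if and only if every connected component $\theta$ of $\lambda/\rho$ with at least $p^2$ nodes is uniform and has $q(\theta)$ a $p$-core.
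\end{thmx}

For example, let $p=3$. The partitions $(3^3)$ and $(6,3,2,1^3)$ both have $3$-quotient $((1),(1),(1))$. The first has $\vv(\lambda)=(9)$ and vertex $C_3\wr C_3$. The second has $3$-core $(3,1^2)$ and three components, so $\vv(\lambda)=(3^3,1^5)$ and the vertex is $C_3^3$. We do not treat $p=2$. Theorem \ref{T;A} fails there, because the vertex of $S^{(2,2)}$ is the normal Klein four-subgroup of $\sym4$.

The hard part of Theorem \ref{T;A} is that a non-uniform component contributes a full Sylow subgroup, however large the power of $p$ in $\dim S^\lambda$ may be. To prove it, we let the endomorphisms of $S^\lambda{\downarrow_{\sym p\times\cdots\times\sym p}}$ act on an $\Ext$ group of polynomial functors that has a basis indexed by ribbon tableaux. The relation between such $\Ext$ groups and rim hooks is due to Cha\l upnik \cite{Ch}, who studied partitions whose $p$-quotient has one non-empty component. The grading on the tableaux is that of Lascoux, Leclerc and Thibon \cite{LLT}. We deform this $\Ext$ group by a cohomology operator, in the sense of Gulliksen \cite{Gu}, attached to the Casimir element. The deformation makes its lowest degree explicit.

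Section 2 fixes the notation. The $\Ext$ groups and their deformation are constructed in Section 3, and their lowest degree is computed in Section 4. Section 5 studies the action of the endomorphisms. Section 6 gives the upper bound for the vertices, and Section 7 completes the proofs of the three theorems.

\section{Notation and Preliminaries}
From now on $p$ is odd. Let $\O$ be the ring of Witt vectors of $\F$ and $\nu_p$ the $p$-adic valuation. The symbols $\uparrow$, $\downarrow$ and $\boxtimes$ stand for induction, restriction and outer tensor product. We put $\mathbf w=\{1,\ldots,w\}$.

\subsection{Vertices and relative traces}\label{S;vertices}
A reference is \cite{Th}. Let $M$ be an $\F G$-module and $H\leq G$. Higman's criterion says that $M$ is relatively $H$-projective if and only if the ideal $\Tr_H^G(\End_H(M))$ of $\End_G(M)$ contains $1$. The isomorphism classes of indecomposable summands $U=\epsilon M$ correspond to those of the simple $\End_G(M)$-modules $L$, through the condition $\epsilon L\neq0$. If the above ideal does not annihilate $L$, then $U$ is relatively $H$-projective. A vertex of an outer tensor product of indecomposable modules is the product of vertices of the factors \cite{Ku}.

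\subsection{Combinatorics}
We use the abacus \cite[2.7]{JK}. The beads of $\lambda$ stand at the integers $\lambda_i-i$ for $i\geq1$, and the runners are the residue classes modulo $p$. A \emph{move} takes a bead from $a$ to the empty position $a+p$. It adds a \emph{ribbon}, that is, a rim $p$-hook, with contents $a+1,\ldots,a+p$. The leg length of the ribbon is the number of beads jumped over.

A \emph{tableau} of shape $\theta=\lambda/\sigma$ is a chain $T=(\sigma=T_0\subset\cdots\subset T_w=\lambda)$ in which each step is a move. Its \emph{spin} is the sum of the leg lengths. Suppose that $\theta$ has a tableau. Each bead $x$ then has an initial position $a_x$ and a final position $b_x=a_x+pm_x$, which do not depend on $T$. We call $x$ \emph{moving} if $m_x>0$. All spins have the same parity. The least spin $d=d(\theta)$ is the number of pairs of beads that stand in different orders in $\sigma$ and $\lambda$. It is attained exactly when no bead $x$ jumps over a bead $y$ with $b_y>b_x$.

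For moving beads with $a_x>a_y$, the \emph{overlap} $o_{xy}=o_{yx}$ is the number of moves of $x$ that start at a position $\leq b_y$. Thus $o_{xy}\leq\min(m_x,m_y)$, and
\begin{equation}\label{E;overlap}
\begin{aligned}
o_{xy}&=m_x&&\text{if } b_x<b_y,\\
m_y-o_{xy}&=\min\bigl(m_y,\lceil (a_x-a_y)/p\rceil-1\bigr)&&\text{if } b_x>b_y.
\end{aligned}
\end{equation}
A skew diagram is connected if and only if its contents form an interval. So $\theta$ is connected if and only if the pairs with $o_{xy}>0$ form a connected graph on the moving beads.

Call $\theta$ \emph{flush} if the moving beads of each runner start at consecutive positions of that runner. The numbers $m_x$ on a runner, read by decreasing $a_x$, then form a partition. If $\sigma$ is the $p$-core of $\lambda$, then $\theta$ is flush, these partitions form the $p$-quotient, and different components of $\theta$ use disjoint sets of runners.

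\subsection{Polynomial functors}
We identify strict polynomial functors \cite{FS} with polynomial $\mathrm{GL}(V)$-modules, where $N=\dim V$ exceeds all degrees considered. Write $\Delta_\lambda$ for a Weyl module, $\nabla_{\lambda/\sigma}$ for a skew Schur functor, with $\nabla_{(n)}=\mathrm{Sym}^n$, and $V^{(1)}$ for the Frobenius twist. The multilinear part of $\nabla_{\lambda/\sigma}$ is the skew Specht module $S^{\lambda/\sigma}$. We use the following facts; see \cite{ABW}, \cite{FS} and \cite[II.4, II.8.19]{Jantzen}.

\smallskip
(P1) Over $\F$ or $\O$, the functor $\nabla_{\lambda/\sigma}$ has a good filtration. It is the tensor product of the Schur functors of the components of $\lambda/\sigma$. The functor $\nabla_{\lambda/\sigma}(V'\oplus V'')$ is filtered by the $\nabla_{\nu/\sigma}(V')\otimes\nabla_{\lambda/\nu}(V'')$. In each bidegree we may use any total order refining dominance, with the smallest $\nu$ at the bottom. For $\sigma=\varnothing$ this is the canonical good filtration in the variable $V'$. The general case arises from it by applying $\Hom(\Delta_\sigma,-)$ in a further variable.

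\smallskip
(P2) The adjunction between direct sum and diagonal gives
\[\Ext^*(\Delta_\sigma\otimes F_1\otimes\cdots\otimes F_w,\nabla_\lambda)\cong\Ext^*\bigl(F_1\boxtimes\cdots\boxtimes F_w,\nabla_{\lambda/\sigma}(V_1\oplus\cdots\oplus V_w)\bigr).\]
It also gives Pirashvili's vanishing lemma: $\Ext^*(V^{(1)},F(V,V))=0$ for any bifunctor $F$ of positive degree in both variables.

\smallskip
(P3) If $F$ has degree $n$, a good filtration and multilinear part $X$, then $F\cong V^{\otimes n}\otimes_{\sym n}X$. Indeed, $\nabla_\lambda$ has a presentation by tensor products of exterior powers. As $p$ is odd, these have presentations by copies of $V^{\otimes n}$. The general case follows from the five lemma. The same holds in several variables. Hence functors with good filtrations have the same homomorphisms as their multilinear parts. In particular, $\End(S^\lambda)$ and $\Hom(S^\lambda,M^\lambda)$ are one-dimensional.

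\smallskip
(P4) Let $\succ$ be the transitive relation generated by the following: $\alpha\succ\beta$ if $\alpha$ arises from $\beta$ by replacing two beads $b<c$ by $a$ and $b+c-a$, where $a<b$ and $\nu_p(b-a)\neq\nu_p(c-a)$. This implies that $\alpha$ dominates $\beta$ and has the same $p$-core. By Jantzen's sum formula, the composition factors of $\nabla_\alpha$ have highest weights $\preceq\alpha$. So $\Hom$ and $\Ext^1$ between $\nabla_\alpha$ and $\nabla_\beta$ vanish when $\alpha$ and $\beta$ are incomparable for $\succeq$. This holds over $\F$, and hence over $\O$.

\subsection{Modules spanned by words}
Let $m=(m_x)$ be a family of non-negative integers with sum $w$, indexed by a finite set of letters. Let $W_m$ be the permutation module of $\sym w$ on the words of \emph{weight} $m$, that is, the words with $m_x$ letters $x$. The operator $E_{xy}^{(s)}$ replaces $s$ letters $y$ by $x$ in all possible ways. The operator $E^{(s)}_{xy,C}$ does so only at the places in $C\subseteq\mathbf w$. We omit $s$ when it is $1$. If $\Gamma$ is a set of $|C|$ letters, then $\det(\Gamma,C)$ is the alternating sum of their arrangements on $C$.

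Given integers $0\leq o_{xy}=o_{yx}\leq\min(m_x,m_y)$ for $x\neq y$, put $f_{xy}=m_y-o_{xy}$ and
\[W_m(o)=\{v\in W_m:\ E_{xy}^{(s)}v=0\ \text{for all $x\neq y$ and all $s>f_{xy}$}\}.\]
The condition for $(x,y)$ has a second form. Fix the places of all other letters, and view $v$ as a function of the set of places of $y$. The condition says that this function is orthogonal to all polynomials of degree $<o_{xy}$ in the indicator functions of the places. It is therefore symmetric in $x$ and $y$. If $o_{xy}=\min(m_x,m_y)$ for all pairs, then $W_m(o)$ is a Specht module by \cite[17.18]{James}, and it is spanned by products of determinants.

\begin{lem}\label{L;words}
Let $0\neq v\in W_m$ and $K\subseteq\mathbf w$.
\begin{enumerate}
\item[(i)] Let $x,y,z$ be distinct. If $E_{xz}^{(s)}v=0$ for $s>a$ and $E_{zy}^{(s)}v=0$ for $s>b$, then $E_{xy}^{(s)}v=0$ for $s>a+b$.
\item[(ii)] Let $v\in W_m(o)$, and let $k_x$ be the largest number of letters $x$ on $K$ in a word of $v$. Then $k_y\leq k_x+f_{xy}$.
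\item[(iii)] Let $v\in W_m(o)$, and suppose that all its words have weight $k$ on $K$. If $k_y=k_x+f_{xy}$, then $E_{xy,\mathbf w\setminus K}\,v=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) follows from the identities
\[E_{xy}^{(s)}=\sum_j(-1)^jE_{xz}^{(s-j)}E_{zy}^{(s)}E_{xz}^{(j)},\qquad
E_{zy}^{(s)}E_{xz}^{(j)}=\sum_{i\leq j}(-1)^iE_{xz}^{(j-i)}E_{xy}^{(i)}E_{zy}^{(s-i)}.\]
The element $\omega=\exp(E_{xy})\exp(-E_{yx})\exp(E_{xy})$ interchanges $x$ and $y$ up to sign. Comparing weights in $\exp(-E_{xy})\omega v=\exp(-E_{yx})\exp(E_{xy})v$ gives
\begin{equation}\label{E;reflection}
\omega v=\sum_{s\geq m_y-m_x}\pm E_{yx}^{(s+m_x-m_y)}E_{xy}^{(s)}v.
\end{equation}
In (ii) only the terms with $s\leq f_{xy}$ survive. So each word of $\omega v$ has at most $k_x+f_{xy}$ letters $x$ on $K$, as required.

For (iii), let $v'=E_{xy,\mathbf w\setminus K}\,v$. Separating $E^{(s+1)}_{xy}v$ by weights on $K$ gives $E_{xy,K}^{(s)}v'=0$ for all $s\geq f_{xy}=k_y-k_x$. Now \eqref{E;reflection}, applied on the places in $K$, shows that $v'=0$.
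\end{proof}

\section{Ribbon modules}
For a skew diagram $\theta=\lambda/\sigma$ with $pw$ nodes, we define the \emph{ribbon module}
\[M_\theta=\Ext^*\bigl(\Delta_\sigma\otimes (V^{(1)})^{\otimes w},\nabla_\lambda\bigr).\]
It is a graded $\F\sym w$-module. In this section we deform it and find a basis.

\begin{lem}\label{L;one}
Let $w=1$. If $\theta$ is a ribbon of leg length $\ell$, then $M_\theta$ is one-dimensional and lies in degree $\ell$. Otherwise $M_\theta=0$.
\end{lem}
\begin{proof}
By (P2), $M_\theta=\Ext^*(V^{(1)},\nabla_\theta)$, and this vanishes if $\theta$ is disconnected. If $\theta$ contains a $2\times2$ square, no hook occurs in a good filtration of $\nabla_\theta$. The other partitions of $p$ are $p$-cores, so again $M_\theta=0$.

Let $\theta$ be a ribbon. If $\ell=0$, then $\nabla_\theta=\mathrm{Sym}^p$ is the injective hull of $V^{(1)}$. If $\ell>0$, cut $\theta$ between two rows into ribbons $\theta'$ and $\theta''$ of smaller sizes. By \cite{AB} there is an exact sequence
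\[0\to\nabla_\theta\to\nabla_{\theta'}\otimes\nabla_{\theta''}\to\nabla_{\zeta}\to0,\]
where the ribbon $\zeta$ is obtained by joining these two rows into one. The lemma follows from (P2) by induction on $\ell$.
\end{proof}

The Casimir element $c=\frac12(\sum_{a,b}E_{ab}E_{ba}-N\sum_aE_{aa})$ of $\mathfrak{gl}(V)$ acts on $\Delta_\lambda$ and $\nabla_\lambda$ as the sum $c(\lambda)$ of the contents of $\lambda$. On a tensor product it acts as $c\otimes1+1\otimes c+\sum E_{ab}\otimes E_{ba}$.

We work over $\F$ or $\O$. For a scalar $\gamma$, a \emph{$\gamma$-complex} is a complex $(X,\partial)$ of polynomial modules with a module endomorphism $h$ of degree $-1$ such that
\[h^2=0,\qquad \partial h+h\partial=c-\gamma.\]
These are the dg modules over the Koszul algebra $S\langle h\rangle$ of the central element $c-\gamma$ of the Schur algebra $S$. A module killed by $c-\gamma$ is a $\gamma$-complex with $h=0$. Let $\EE^i(X,Y)$ be the group of morphisms $X\to Y[i]$ in the derived category of $S\langle h\rangle$.

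The kernel of $S\langle h\rangle\otimes_SX\to X$ is $X[1]$. As a complex, this extension is $X\oplus X[1]$, and $h$ has the identity map as an additional component from $X$ to $X[1]$. Its class is a natural morphism $t:X\to X[2]$. We obtain an exact sequence
\begin{equation}\label{E;les}
\cdots\to\EE^{i-2}(X,Y)\xrightarrow{\ t\ }\EE^i(X,Y)\to\Ext^i(X,Y)\to\EE^{i-1}(X,Y)\to\cdots.
\end{equation}
Suppose that $X$ and $Y$ are bounded and that $\Ext^*(X,Y)$ lies in degrees of one parity. Then so does $\EE^*(X,Y)$, and $t$ is injective on it with cokernel $\Ext^*(X,Y)$.

Fix a $p$-core $\rho$. Over $\F$ we take $\gamma=c(\rho)$ and use only the blocks with $p$-core $\rho$. All their partitions have content sum $\gamma$ modulo $p$. The Lie algebra acts trivially on $V^{(1)}$. So $\sF X=X\otimes V^{(1)}$ is an exact functor on $\gamma$-complexes, and it commutes with $t$. It preserves our blocks by Lemma \ref{L;one}. If $\sigma$ and $\lambda$ have $p$-core $\rho$, put
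\[\tM_\theta=\EE^*(\sF^w\Delta_\sigma,\nabla_\lambda).\]
This is a graded $\F[t]\sym w$-module.

Over $\O$, let $\mathcal N$ be the complex $\mathrm{Sym}^pV\xrightarrow{\mathsf n}\Gamma^pV$ in degrees $-1$ and $0$, where $\mathsf n$ is the norm map to the divided power. The map $\mathsf n$ is injective, and its cokernel is the $\F$-space $V^{(1)}$. So $\mathsf n^{-1}E_{ab}$ and $p\,\mathsf n^{-1}$ are defined over $\O$. For a $\gamma$-complex $X$ and $z\in\O$, equip $X\otimes\mathcal N$ with
\begin{equation}\label{E;homotopy}
h_z=h\otimes1+\sum_{a,b}E_{ab}\otimes\mathsf n^{-1}E_{ba}+z\otimes p\,\mathsf n^{-1},
\end{equation}
using the usual sign rule. Then $h_z^2=0$, because $\mathcal N$ has two terms and $h$ commutes with the $E_{ab}$. Moreover,
\[\partial h_z+h_z\partial=c-\gamma-\tbinom p2+zp.\]

Over $\F$ this is again a $\gamma$-complex, and both cohomology groups of $\mathcal N$ are $V^{(1)}$. Hence there is a natural triangle
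\begin{equation}\label{E;triangle}
\sF X[1]\to(X\otimes\mathcal N,h_z)\to\sF X\xrightarrow{\ e(z)\ }\sF X[2].
\end{equation}
Modulo $p$, the map $p\,\mathsf n^{-1}$ is minus the composite $\Gamma^pV\to V^{(1)}\to\mathrm{Sym}^pV$. Comparison with the extension that defines $t$ gives $e(z)=e(0)+\varepsilon zt$, with a fixed sign $\varepsilon$. Put $e=\varepsilon\, e(-1)$, and let $e_i$ be the operator that $e$ induces on $\tM_\theta$ through the $i$th factor $\sF$. The $e_i$ commute, by naturality. They are permuted by $\sym w$, because the flip $\sF(X\otimes\mathcal N)\cong(\sF X)\otimes\mathcal N$ respects \eqref{E;homotopy}.

\begin{lem}\label{L;eigenvalue}
Let $\theta=\lambda/\sigma$ be the ribbon added by a move from $a$ to $a+p$. Then $\tM_\theta$ is free of rank one over $\F[t]$, and $e_1$ acts on it as $at$.
\end{lem}
\begin{proof}
The first claim follows from Lemma \ref{L;one} and \eqref{E;les}. Let $z=-a-1$. Since $c(\lambda)=c(\sigma)+\binom p2-zp$, the complex $Y=(\Delta_\sigma\otimes\mathcal N,h_z)$ is a $c(\lambda)$-complex over $\O$. The $\O$-module $\Ext^*(Y,\nabla_\lambda)$ is torsion. Its counterpart over $\F$ has dimension $2$, by \eqref{E;triangle} and Lemma \ref{L;one}. By the universal coefficient theorem, the $\O$-module is non-zero in exactly one degree.

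By \eqref{E;les}, $\EE^*(Y,\nabla_\lambda)$ is non-zero in infinitely many degrees over $\O$, and therefore also over $\F$. If $e(z)$ were non-zero on $\tM_\theta$, then \eqref{E;triangle} would make it one-dimensional over $\F$. Hence $e-at=\varepsilon\, e(z)$ acts as zero.
\end{proof}

\begin{prop}\label{P;basis}
For each size, fix a total order on partitions that refines dominance. Then $\tM_\theta$ has an $\F[t]$-basis $\{v_T\}$, indexed by the tableaux of shape $\theta$, with the following properties.
\begin{enumerate}
\item[(i)] The degree of $v_T$ is the spin of $T$, and $\tM_\theta/t\tM_\theta=M_\theta$.
\item[(ii)] For $0<k<w$, the spans of the sets $\{v_T:T_k\leq\nu\}$ form a filtration that is stable under $\sym k\times\sym{w-k}$ and all $e_i$. Its section at $\nu$ is $\tM_{\nu/\sigma}\otimes_{\F[t]}\tM_{\lambda/\nu}$, compatibly with these actions and with the filtrations for the other values of $k$.
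\item[(iii)] Modulo $t$, these filtrations are those induced by {\rm(P1)}.
\end{enumerate}
\end{prop}
\begin{proof}
We use induction on $w$. Let $\sB X\to X$ be the bar resolution over $S\langle h\rangle$. It is exact in $X$, and its terms are projective $S$-modules. Morphisms out of $X$ in the derived category are homotopy classes of maps out of $\sB X$. The canonical Weyl filtration of projective modules, with the largest weight at the bottom, is exact and is preserved by all module maps. So it filters $\sB X$ by $\gamma$-subcomplexes with sections $\Delta_\nu\otimes C_\nu$. Here $C_\nu$ is the dg module over the exterior algebra $\F\langle h\rangle$ dual to $\Hom(\sB X,\nabla_\nu)$, and
\[\Ext^*_{\F\langle h\rangle}(C_\nu,\F)=\EE^*(X,\nabla_\nu).\]

Take $X=\sF^k\Delta_\sigma$. By induction the last group is the free $\F[t]$-module $\tM_{\nu/\sigma}$. A homogeneous basis of it defines a quasi-isomorphism from $C_\nu$ to a sum of shifts of $\F$. Composition therefore gives an isomorphism
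\[\tM_{\nu/\sigma}\otimes_{\F[t]}\tM_{\lambda/\nu}\cong\EE^*\bigl(\sF^{w-k}(\Delta_\nu\otimes C_\nu),\nabla_\lambda\bigr).\]
It respects the endomorphisms of $X$ and the natural transformations of $\sF^{w-k}$.

Now replace $\sF^w\Delta_\sigma$ by $\sF(\sB\sF)^{w-1}\Delta_\sigma$, which carries the filtrations for all $k$ at once. Each of them comes from exact subfunctors of a different factor $\sB$. So they generate a distributive lattice, whose elementary sections are indexed by the sequences $T=(\sigma,T_1,\ldots,T_{w-1},\lambda)$. By the last display and Lemma \ref{L;one}, $\EE^*(-,\nabla_\lambda)$ vanishes on the section $T$ unless $T$ is a tableau. For a tableau it is free on one generator, whose degree is the spin.

All spins have the same parity, so all connecting maps vanish. We obtain a distributive lattice of submodules of $\tM_\theta$ with these sections. Let $v_T$ be a homogeneous lift of the generator to the intersection of the steps indexed by $T_1,\ldots,T_{w-1}$. This gives (i) and (ii).

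Finally, $\Ext^*(\Delta_{\nu'},\nabla_{\nu''})=0$ for $\nu'\neq\nu''$. So each step induced by (P1) lies in the corresponding step of (ii). Their dimensions agree, again by parity.
\end{proof}

In the same way, (P1) and Lemma \ref{L;one} show that $M_\theta=0$ whenever $\theta$ has no tableau.

Put $I_\theta=\tM_\theta/(t-1)\tM_\theta$, and let $\pi_i$ be the action of $e_i$ on it. By Lemma \ref{L;eigenvalue}, $\pi_i$ is triangular in the basis $\{v_T\}$. Its diagonal entry at $T$ is the runner of the $i$th move, regarded as an element of $\F$. Let $G^j\subseteq I_\theta$ be the span of the $v_T$ of spin at most $d+2j$. It is the image of $\tM_\theta^{d+2j}$, so it is $\sym w$-stable, and
\begin{equation}\label{E;graded}
\pi_iG^j\subseteq G^{j+1},\qquad G^j/G^{j-1}=M_\theta^{d+2j}.
\end{equation}
On these sections $\pi_i$ induces $e_i$.

\begin{lem}\label{L;two}
Let $w=2$ and $s=(1,2)$.
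\begin{enumerate}
\item[(i)] If one bead moves twice, then $s$ acts on $M_\theta$ as $1$. If a second bead moves into the position left by the first, then $s$ acts as $-1$.
\item[(ii)] If $\theta$ has two components, both ribbons, then the lower step of the filtration of $M_\theta$ is not $s$-stable.
\item[(iii)] If two beads on different runners move and their overlap is $1$, then $s$ acts as $1$ on the line $I_\theta/G^0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Here $\dim M_\theta=1$. The Euler characteristic of the $(-1)$-eigenspace of $s$ is the coefficient of the Schur function $s_\lambda$ in $s_\sigma\sum_{i<j}x_i^px_j^p$. This is $0$ in the first case and $\pm1$ in the second.

(ii) Let $\theta'$ and $\theta''$ be the ribbons. Then $M_\theta$ is the sum of two lines, which come from $\nabla_{\theta'}(V_1)\otimes\nabla_{\theta''}(V_2)$ and $\nabla_{\theta''}(V_1)\otimes\nabla_{\theta'}(V_2)$. They are interchanged by $s$, and one of them is the lower step.

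(iii) Let the beads be $x$ and $y$, with $a_y<a_x<a_y+p$. The spin is $d$ if $x$ moves first and $d+2$ otherwise. The two eigenlines of $\pi_1$ are interchanged by $s$, so $s$ has both eigenvalues $\pm1$ on $I_\theta$.

If $b_x+p$ is empty, enlarge $\theta$ by a second move of $x$. The new ribbon module is one-dimensional in its top degree, where the order of moves is $y,x,x$. There $(2,3)$ acts as $1$ by (i), and hence so does $(1,2)$.

If $b_x+p$ holds a bead $x'$, enlarge $\theta$ by letting $x'$ start at $b_x$. The new ribbon module is one-dimensional in its lowest degree, where the order is $x',x,y$. There $(1,2)$ acts as $-1$ by (i), and hence so does $(2,3)$. Thus $s$ acts on $G^0$ as $-1$.
\end{proof}

\section{The lowest degree of a ribbon module}
In this section $\theta=\lambda/\sigma$ is flush. We use its moving beads as letters, with weight $m=(m_x)$. Let $\pi_i$ act on $W_m$ by multiplying each word by the runner of its $i$th letter.

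\begin{lem}\label{L;generic}
Up to a scalar, there is a unique non-zero map $I_\theta\to W_m$ that commutes with $\sym w$ and all $\pi_i$. It is injective. Its image is induced from the outer tensor product of the Specht modules of the partitions attached to the runners.
\end{lem}
\begin{proof}
Suppose first that only one runner is used, with partition $\mu$. The tableaux of shape $\theta$ are then the standard $\mu$-tableaux. They all have the same spin, so $I_\theta\cong M_\theta$. Let $T^+$ and $T^-$ be the tableaux filled by rows and by columns. For every $k$, the shape $T_k^+$ is the most dominant possible and $T_k^-$ is the least dominant. Let $\xi(v)$ be the coefficient of $v_{T^+}$ in $v$. By Proposition \ref{P;basis} and Lemma \ref{L;two} (i), $\xi$ is an eigenvector of all $\pi_i$ and is invariant under the row group of $T^+$. Likewise, the column group of $T^-$ acts on $v_{T^-}$ by its sign. So $\xi$ defines a map $I_\theta\to M^\mu=W_m$.

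We show by induction on $w$ that $\xi$ is non-zero on every non-zero $\sym w$-submodule $Y$. Let $\square$ be the lowest node that contains $w$ in a tableau occurring in $Y$. Let $T$ be obtained by filling $\mu\setminus\square$ by rows and putting $w$ in $\square$. By induction, $v_T$ occurs in some $v\in Y$. Every $v_{T'}$ occurring in $Y$ has $T'_k\leq T_k$ for all $k$.

Suppose that $T\neq T^+$. Then $w-1$ lies in a lower row than $\square$ and is not adjacent to it. The image of $v$ in the section $M_{\lambda/T_{w-2}}$ spans the lower step. By Lemma \ref{L;two} (ii), $(w-1,w)v$ involves a tableau in which $w$ lies lower than $\square$. This contradicts the choice of $\square$.

So the map is injective. The image of $v_{T^-}$ is alternating in the columns, and hence is a non-zero multiple of a polytabloid. Comparing dimensions shows that the image of $I_\theta$ is $S^\mu$.

In general, $\sym w$ permutes the generalized eigenspaces of $(\pi_1,\ldots,\pi_w)$ transitively. So $I_\theta$ is induced from the one in which the runners are used one after another. By Proposition \ref{P;basis}, that eigenspace is the outer tensor product of the modules for the single runners. Uniqueness follows from $\dim\Hom(S^\mu,M^\mu)=1$.
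\end{proof}

We identify $I_\theta$ with its image in $W_m$.

\begin{prop}\label{P;lowest}
We have $M_\theta^d=G^0=W_m(o)$, where $o$ is the family of overlaps. This remains true if $o_{xy}$ is replaced by $\min(m_x,m_y)$ for all pairs on a common runner.
\end{prop}
\begin{proof}
We first show that $G^0$ satisfies the condition for each pair with $a_x>a_y$. On a common runner, even the stronger condition holds by Lemma \ref{L;generic}. For different runners we may assume that $o=o_{xy}>0$. We use induction on the number of moving beads.

Suppose that only $x$ and $y$ move, so that $I_\theta=W_m$. Consider two consecutive moves, made by different beads. Interchanging them affects the spin only if their starting positions differ by less than $p$. In that case the order in which the smaller position comes first has spin larger by $2$. So the spin is maximal only when all moves are made in increasing order of position, and counting jumps shows that it is then $d+2o$. Hence $I_\theta/G^{o-1}$ is a one-dimensional quotient of $W_m$. It is the trivial module: this is automatic for $w\geq3$, and is Lemma \ref{L;two} (iii) for $w=2$. Thus $G^{o-1}$ consists of the vectors with coefficient sum zero. By \eqref{E;graded}, it contains the image of $G^0$ under every polynomial of degree $<o$ in the $\pi_i$. This is the required condition.

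Now suppose that more beads move. Call a moving bead $z$ \emph{extreme} if $a_z$ or $b_z$ is the largest or the smallest among the moving beads. If $a_z$ or $b_z$ is the largest, let $\nu$ be obtained from $\sigma$ by making all moves of $z$. Among the shapes $T_{m_z}$, only $\nu$ has a moving bead at a position $\geq b_z$. So $\nu$ is maximal among them for dominance. With a suitable total order, Proposition \ref{P;basis} gives a surjection
\[I_\theta\to I_{\nu/\sigma}\otimes I_{\lambda/\nu}=I_{\lambda/\nu}.\]
It maps $G^0$ into the space $G^0$ of the flush diagram $\lambda/\nu$, since $d(\theta)\leq d(\nu/\sigma)+d(\lambda/\nu)$. By Frobenius reciprocity and the uniqueness in Lemma \ref{L;generic}, it is a non-zero multiple of the map that extracts the words beginning with $m_z$ letters $z$. As $G^0$ is $\sym w$-stable, induction gives the conditions for all pairs that do not involve $z$.

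If $a_z$ or $b_z$ is the smallest, make the moves of $z$ last. The resulting shape $T_{w-m_z}$ is the only one with a moving bead at a position $\leq a_z$. It is again maximal for dominance, and the same conclusion follows.

It remains to treat the case where no bead other than $x$ and $y$ is extreme. Both are then extreme. A third bead $z$ lies between them in $\sigma$ and in $\lambda$, and the conditions for $\{x,z\}$ and $\{z,y\}$ are known. If $b_x<b_y$, then $f_{yz}=f_{zx}=0$, and Lemma \ref{L;words} (i) applies. If $b_x>b_y$, it applies by \eqref{E;overlap} and the inequality $(\lceil u\rceil-1)+(\lceil u'\rceil-1)\leq\lceil u+u'\rceil-1$. Hence $G^0\subseteq W_m(o)$ for both choices of $o$.

To finish, we show that $\dim W_m(o)$ is at most the number of tableaux of spin $d$. Here $o$ is the family of overlaps, and we allow any diagram with a tableau, flush or not. We use induction on $w$. Write $v=\sum_xx\,v_x$ according to the first letter. Filter $W_m(o)$ by the largest $a_x$ with $v_x\neq0$, and consider this $x$. We use the second form of the defining conditions. If $a_y>a_x$, then $v_y=0$, so $v_x$ satisfies the condition for $\{x,y\}$ with the same $o_{xy}$. If $a_y<a_x$, it satisfies it with $o_{xy}-1$. The conditions for pairs that do not involve $x$ pass to $v_x$ unchanged.

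Suppose that some bead $y$ has $a_x<a_y\leq a_x+p$ and $b_y>b_x$. Then $o_{xy}=m_x$, while the words of $v_x$ have only $m_x-1$ letters $x$. This forces $v_x=0$, a contradiction. So a move of $x$ can begin a tableau of spin $d$. The conditions just listed include those of the diagram left after this move. The bound follows by induction.
\end{proof}

\section{Endomorphisms over the base group}
Let $\lambda\vdash n$ have $p$-core $\rho$ and $p$-weight $w$. Put $\theta=\lambda/\rho$ and $M=M_\theta$. Let $B=\sym p^w$ be the base group of $\sym p\wr\sym w$, acting on the last $pw$ points. The block of $\rho$ cuts out the summand $S^\rho\boxtimes S^\theta$ of the restriction of $S^\lambda$ to $\sym{|\rho|}\times\sym{pw}$. The group $\sym w$ acts by conjugation on
\[\E=\End_B(S^\theta).\]
By (P2) and (P3), $\E$ acts on $M$. The action is compatible with $\sym w$, preserves the degree, and commutes with the $e_i$, which act through the first argument of $\Ext$. In the same way, $\End_B(S^\lambda)$ acts on
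\[\Ext^*\bigl(V^{\otimes|\rho|}\otimes(V^{(1)})^{\otimes w},\nabla_\lambda\bigr)=S^\rho\otimes M.\]

\begin{lem}\label{L;traces}
Let $Y$ be a proper Young subgroup of $B$. Then $\Tr_Y^B(\End_Y(S^\lambda))$ annihilates $S^\rho\otimes M$.
\end{lem}
\begin{proof}
Such a trace factors through a module induced from $Y$. The functor attached to this module as in (P3) has, in one of its variables, the form covered by the vanishing lemma in (P2).
\end{proof}

Put $\K=M^d=W_m(o)$, where $o_{xy}=\min(m_x,m_y)$ for beads on a common runner. Number the runners $1,\ldots,p$ by decreasing position of their last beads in $\rho$. The \emph{colour} of a letter is the number of its runner. For $i\in\mathbf w$ and $C\subseteq\mathbf w$, put $\pi_C=\sum_{j\in C}\pi_j$ and
\begin{align*}
F_i^r&=\{v\in\K:\ \text{the $i$th letter of each word of $v$ has colour $>r$}\},\\
N_C&=\{v\in\K:\ \pi_Cv\in\K\}.
\end{align*}

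\begin{lem}\label{L;stable}
The subspaces $F_i^r$ and $N_C$ are $\E$-submodules.
\end{lem}
\begin{proof}
By \eqref{E;graded}, $N_C$ is the kernel of $\sum_{j\in C}e_j$ on $M^d$. For the other subspaces we may take $i=1$. One ribbon can be added to $\rho$ on each runner. So the sections of the filtration of $I_\theta$ by $T_1$ have distinct $\pi_1$-eigenvalues, and the $F_1^r$ are the steps of the induced filtration of $\K$.

Let $\phi\in\E$. As $S^\rho$ is projective, there is $\psi\in\End_\F(S^\rho)$ with $\Tr_1^{\sym{|\rho|}}(\psi)=1$. Extend $\psi\otimes\phi$ by zero to $S^\lambda$. Let $\phi'$ be its relative trace from $B$ to $\sym{|\rho|+p}\times\sym p^{w-1}$. The cosets that preserve the first orbit of length $p$ of $B$ contribute $1\otimes\phi$. The stabilizer in $B$ of any other coset is a proper Young subgroup. By Lemma \ref{L;traces}, $\phi'$ acts on $S^\rho\otimes M$ as $1\otimes\phi$. On the other hand, $\phi'$ commutes with $\sym{|\rho|+p}$. By (P3) it preserves the canonical filtration in (P1). Now apply Proposition \ref{P;basis} (iii).
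\end{proof}

\begin{lem}\label{L;product}
There are a set partition of $\mathbf w$ and a non-zero $\E$-submodule $X=\bigotimes_DX_D$ of $\K$, with one factor for each part $D$, such that the following hold.
\begin{enumerate}
\item[(i)] Each part is either a column or a plain part. For a \emph{column}, $X_D=\F\det(\Gamma,D)$, where $\Gamma$ contains letters of at least two colours. For a \emph{plain part}, $X_D$ is a Specht module on letters of one colour. Different plain parts have different colours.
\item[(ii)] Any two letters with $o_{xy}>0$ occur together in some part.
\end{enumerate}
\end{lem}
\begin{proof}
We find $X$ as an intersection of subspaces $F_i^r$ and $N_C$. We do this for every $\K=W_m(o)$ in which $o_{xy}=\min(m_x,m_y)$ for letters of equal colour, by induction on the number of colours. For one colour, take $X=\K$. Otherwise let $A$ be the set of letters of the least colour $r$, and let $A'$ be the set of the remaining letters.

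Let $k$ be the largest integer vector such that
\[0\leq k\leq m,\qquad k_x=0\ \text{for }x\in A,\qquad k_y\leq k_x+f_{xy}\ \text{for all }x\neq y.\]
It exists because the solutions are closed under taking maxima. Define $k'$ in the same way, with $A'$ in place of $A$. Put $l=m-k-k'$ and $\Gamma_j=\{x:l_x\geq j\}$ for $1\leq j\leq\max l$. Divide $\mathbf w$ into sets $K$, $K'$ and $C_j$, of sizes $\sum k_x$, $\sum k'_x$ and $|\Gamma_j|$. Put $u=\bigotimes_j\det(\Gamma_j,C_j)$. We claim that
\begin{equation}\label{E;intersection}
\bigcap_{i\in K}F_i^r\cap\bigcap_{i\in K'}N_{\{i\}}\cap\bigcap_jN_{C_j}=\K\cap(W_k\otimes u\otimes W_{k'}),
\end{equation}
where $W_k$ is placed on $K$ and $W_{k'}$ on $K'$. The right side lies in the left, because the relevant operators $\pi_C$ act on it as scalars.

For the other inclusion, write $x\to y$ if $k_y=k_x+f_{xy}$. If $x\to y$ and $k_x=m_x$, then $k_y=m_y$. Let $y\in A'$ have $l_y>0$. Then $y$ can be reached by arrows from some $x\in A$. For otherwise we could add $1$ to $k$ at all the letters from which $y$ can be reached. Lemma \ref{L;words} (iii) and commutators show that $E_{xy,\mathbf w\setminus K}$ kills every $v\in\K$ of weight $k$ on $K$. If also $v\in N_C$ with $C\cap K=\varnothing$, it kills $\pi_Cv$ as well. Since $x$ and $y$ lie on different runners, $[E_{xy,\mathbf w\setminus K},\pi_C]$ is a non-zero multiple of $E_{xy,C}$. So $E_{xy,C}v=0$.

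Fix $z\in A$ with $m_z$ maximal. Then $E_{zx}$ kills $\K$ for all $x\in A\setminus\{z\}$. One more commutator, if $x\neq z$, gives
\begin{equation}\label{E;kill}
E_{zy,C}\,v=0\qquad\text{for all }y\in A'.
\end{equation}
This is trivially true when $l_y=0$.

Let $v\neq0$ lie in the left side of \eqref{E;intersection}. By Lemma \ref{L;words} (ii) and the maximality of $k$, it has weight $k$ on $K$. By \eqref{E;kill} with $C=\{i\}$, no letter of $A'$ occurs on $K'$. So, in the same way, $v$ has weight $k'$ on $K'$. Now interchange $A$ and $A'$ in the argument with arrows. For each $x\in A$ with $l_x>0$, we get some $y\in A'$ such that
\begin{equation}\label{E;kill2}
E_{yx,C_j}v=0\qquad\text{for all }j.
\end{equation}
Together with \eqref{E;kill}, this gives $E_{zx,C_j}v=0$ for all $j$ and all letters $x\neq z$.

It follows that every word of $v$ has a letter $z$ on each $C_j$. There are $\max l\geq l_z$ such sets, so it has exactly one. The equations now say that a coefficient of $v$ changes sign when $z$ is interchanged with another letter on $C_j$. As $p$ is odd, the letters on $C_j$ are therefore distinct, and $v$ is alternating on $C_j$. The only sets of sizes $|\Gamma_j|$ that together contain each $x$ exactly $l_x$ times are the $\Gamma_j$. This proves \eqref{E;intersection}.

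The polynomial $\exp(sE_{xy})u$ has degree $l_y-\min(l_x,l_y)$ in $s$, and such degrees add in tensor products. For $x\in A$ and $y\in A'$ we have $l_y=m_y-k_y\geq o_{xy}$, and similarly $l_x\geq o_{xy}$. So these pairs impose no condition on $W_k\otimes u\otimes W_{k'}$. It follows that \eqref{E;intersection} equals
\[W_k(o')\otimes u\otimes W_{k'}(o'),\qquad\text{where }o'_{xy}=\max\bigl(0,o_{xy}-\min(l_x,l_y)\bigr).\]
For $x,y\in A'$, the number $\min(k_x,k_y)+\min(l_x,l_y)$ is the least of $m_x$, $m_y$, $k_x+l_y$ and $k_y+l_x$. So it lies between $o_{xy}$ and $\min(m_x,m_y)$. Hence $o'_{xy}\leq\min(k_x,k_y)$, with equality for letters of equal colour. The same holds for $k'$ on $A$.

Thus $W_{k'}(o')$ is a Specht module, and the induction hypothesis applies to $W_k(o')$. In particular, \eqref{E;intersection} is non-zero. Each $\Gamma_j$ contains $z$, and it contains a letter of $A'$ by \eqref{E;kill2}. For $i\in K$ and $C\subseteq K$, the subspaces $F_i^{r'}$ and $N_C$ induce the corresponding subspaces of the factor $W_k(o')$. This gives $X$ and proves (i). Finally, if $o_{xy}>0$, then either $x,y\in\Gamma_1$ or $o'_{xy}>0$. This proves (ii).
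\end{proof}

The next proposition is the main step in the proof of the lower bound.

\begin{prop}\label{P;linked}
Let $\theta$ be connected and non-uniform. Then $M$ has a simple $\E$-submodule $L$ on which $\phi$ and $\tau\phi\tau^{-1}$ act in the same way, for all $\phi\in\E$ and $\tau\in\sym w$.
\end{prop}
\begin{proof}
For any simple $\E$-module $L$, the permutations $\tau$ with this property form a group. Call $i$ and $j$ \emph{linked} for $L$ if $(i,j)$ lies in this group. This is an equivalence relation on $\mathbf w$, and it depends only on the isomorphism class of $L$. We have to find $L$ with a single class. If $(i,j)$ acts as a scalar on an $\E$-submodule of $M$, then $i$ and $j$ are linked for all composition factors of that submodule. If $L\subseteq M$, then $\tau L$ is a simple submodule, and its classes are the images under $\tau$ of those of $L$.

\smallskip
\emph{Case 1: at least two runners are used.}
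Let $L$ be a simple submodule of the module $X$ in Lemma \ref{L;product}. Each column lies in one class. Call two parts adjacent if they have a letter in common. The parts form a connected graph, and no two plain parts are adjacent. So it suffices to show that a column $C$ and an adjacent part $D$ lie in one class.

Let $\tau$ run through the permutations of $C\cup D$. Let $X_1$ be the sum of the $\tau X$ for which $\tau C$ meets both $C$ and $D$. Let $X_2$ be the sum of those with $\tau C\subseteq D$. If $D$ is a column with the same letters as $C$, then the Pl\"ucker relation $v=\sum_{j\in D}(i,j)v$, for $i\in C$ and $v\in X$, gives $X\subseteq X_1$.

Otherwise we may assume that some letter of $C$ does not occur in $D$, after interchanging $C$ and $D$ if both are columns. Then $X\cap X_2=0$. The module $X_D$ is spanned by products of determinants, one of which has a letter in common with $C$. The exterior product of two determinants with a common letter is zero. Hence $X\subseteq X_1+X_2$, and $X$ embeds in a quotient of $X_1$.

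In both situations $L$ is a composition factor of $X_1$. So the class $K$ that contains $C$ meets $D$. If $D$ is a column, we are done. Let $D$ be plain, and suppose that there are $i\in D\cap K$ and $j\in D\setminus K$. The sum $Z$ of the transpositions of $D$ acts on $X$ as a scalar. Among the identity and these transpositions, only $(i,j)$ sends $K$ to $(i,j)K$. So for $0\neq v\in L$, the component of $Zv$ in the $(i,j)L$-isotypic part of the socle of $M$ is $(i,j)v$. This contradicts $Zv\in\F v$.

\smallskip
\emph{Case 2: one runner is used, with partition $\mu$.}
The leg length of the ribbon attached to a node of $\mu$ is a weakly decreasing function of the content of the node. It is not constant on $\mu$. Suppose first that it is not constant on the first column. Let $k\geq2$ be least such that $(k,1)$ has a larger leg length than $(1,1)$. Among the subpartitions of $\mu$ of size $k$, the column $(1^k)$ is the least dominant, and it alone has the largest spin.

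Apply $\mathrm{RHom}(V^{(1)},-)$ in the last $w-k$ variables of $\nabla_\theta(V_1\oplus\cdots\oplus V_w)$, taken in degree $(p,\ldots,p)$. By (P1), the resulting complex is filtered. Its non-acyclic sections are indexed by these subpartitions, and each has cohomology in a single degree. The section of $(1^k)$ is the bottom one, and its degree is smaller than all the others. So it is a canonical truncation of the complex, and it is preserved by $\E$.

Hence the span $\Sigma$ of the $v_T$ in which $1,\ldots,k$ form a column is an $\E$-submodule. As an $\sym k$-module, $\Sigma$ is a sum of sign modules, and $M/\Sigma$ is filtered by other Specht modules. These have no sign submodule, as $p$ is odd. So $\Sigma$ consists of all the vectors that are alternating on $\{1,\ldots,k\}$. Thus, for every $k$-set $C$, the vectors alternating on $C$ form a non-zero $\E$-submodule $\Sigma_C$.

Take a simple submodule $L\subseteq\Sigma_C$ and $0\neq v\in L$. Then $C$ lies in one class. Suppose that $j$ lies outside this class. Fix $i\in C$ and put $C'=(C\setminus\{i\})\cup\{j\}$. Then
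\[v-\sum_{a\in C\setminus\{i\}}(a,j)v\in\Sigma_{C'}.\]
None of the modules $(a,j)L$ is isomorphic to $L$. Taking the $L$-isotypic component gives $v\in\Sigma_{C'}$. So $j$ is linked to $C$, a contradiction.

Finally, suppose that the leg length is constant on the first column. Let $k\geq2$ be least such that $(1,k)$ has a smaller leg length than $(1,1)$. The section of the row $(k)$ is now the top one, and its degree is larger than all the others. So the span of the $v_T$ in which $1,\ldots,k$ do not form a row is an $\E$-submodule. In $M=S^\mu\subseteq W_m$, let $z$ be the letter of the first row. Then this submodule is the kernel of the map that extracts the words beginning with $k$ letters $z$, by (P1) for $\nabla_\mu$.

Let $L$ be any simple submodule of $M$. If a word occurring in $L$ has the letter $z$ throughout a $k$-set $C$, then $L$ embeds in an $\E$-quotient of $M$ on which the permutations of $C$ act trivially. So $C$ lies in one class. As $m_z\geq k\geq2$, the places of $z$ in any such word lie in one class $K$. Suppose that $j\notin K$, and let $y$ be the $j$th letter of the word. Replace this letter by $z$, and consider the coefficient of the new word in $E_{zy}v=0$, for $v\in L$. It shows that $L$ involves a word in which $z$ occupies $j$ and $m_z-1$ places of $K$. This is a contradiction.
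\end{proof}

\section{An upper bound for the vertices}
In this section the Specht modules are taken over $\O$, unless they are acting on a ribbon module. For a skew diagram $\theta$, put $\delta(\theta)=(\mathrm{rank}\,S^\theta)/|\theta|!$. For $\nu\subseteq\lambda$, put
\[u(\lambda/\nu)=\delta(\nu)\delta(\lambda/\nu)/\delta(\lambda).\]
Call $\nu$ \emph{isolated} in $\lambda$ if it is $\succeq$-incomparable with every other partition of $|\nu|$ contained in $\lambda$. In that case, by (P4), the section $\nabla_\nu\boxtimes\nabla_{\lambda/\nu}$ in (P1) splits off in a unique way. Let $\epsilon_\nu$ be the corresponding idempotent endomorphism of $S^\lambda$. Taking ordinary traces shows that its relative trace from $\sym{|\nu|}\times\sym{|\lambda/\nu|}$ to $\sym{|\lambda|}$ is the scalar $u(\lambda/\nu)$. Call $\nu$ \emph{detachable} from $\lambda$ if it is isolated and $u(\lambda/\nu)$ is a unit of $\O$.

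Suppose that $\lambda$ has $p$-core $\rho$, and that $\lambda/\rho$ is connected and uniform with $q(\lambda/\rho)=\mu$. For a partition $\kappa$, let $\widehat\kappa$ be the partition with $p$-core $\rho$ whose $p$-quotient consists of $\kappa$ on the runner of $\mu$. Thus $\widehat\varnothing=\rho$ and $\widehat\mu=\lambda$.

\begin{lem}\label{L;detach}
\begin{enumerate}
\item[(i)] The $p$-core of any partition is detachable from it.
\item[(ii)] Let $\lambda=\widehat\mu$ be as above. If $\kappa$ is detachable from $\mu$, then $\widehat\kappa$ is detachable from $\lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
A $p$-core is comparable with no other partition, so it is isolated. In (ii), let $J$ be the interval from the least initial position to the greatest final position of a moving bead. By uniformity, every other runner is either full or empty within $J$.

Suppose that $\nu\subseteq\lambda$ is joined to $\widehat\kappa$ by a monotone chain of the relations that generate $\succ$. Both partitions lie between $\rho$ and $\lambda$, so their beads agree with those of $\rho$ outside $J$. Every member of the chain lies between them in the dominance order, and so has the same property. It also has $p$-core $\rho$, and hence the same number of beads as $\rho$ on each runner within $J$. So it has the form $\widehat{\kappa'}$. Passing from $\kappa'$ to $\widehat{\kappa'}$ multiplies the distances between beads by $p$. The chain therefore comes from a chain that joins $\kappa$ to some $\kappa'$ with $\widehat{\kappa'}=\nu$. Counting the nodes of each content shows that $\kappa'\subseteq\mu$. So $\kappa'=\kappa$, and $\widehat\kappa$ is isolated.

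Write $u(\lambda/\widehat\kappa)=\sum_K\epsilon_K$, where the $\epsilon_K$ are the conjugates of $\epsilon_{\widehat\kappa}$, indexed by the sets $K$ of $|\widehat\kappa|$ points. Reduce modulo $p$ and act on $S^\rho\otimes M$. By Lemma \ref{L;traces}, only the $B$-stable sets $K$ contribute. Such a set contains $j\geq|\kappa|$ orbits of length $p$. If $j>|\kappa|$, then $\epsilon_K$ acts as zero, because $j$ ribbons cannot be removed from $\widehat\kappa$. The remaining terms are the $\sym w$-conjugates of $\epsilon_{\widehat\kappa}$. With $\widehat\kappa=\rho$, this argument applies to any $\lambda$ and gives $u(\lambda/\rho)\equiv1\pmod p$. This proves (i).

In (ii) we have $M=S^\mu$, and $\epsilon_{\widehat\kappa}$ induces an idempotent $\sym{|\kappa|}$-endomorphism of $M$. By Proposition \ref{P;basis} and Lemma \ref{L;generic}, its image is a sum of copies of $S^\kappa$. Its kernel is filtered by modules $S^{\kappa'}$ with $\kappa\neq\kappa'\subseteq\mu$. By (P3) and (P4), the only such idempotent is the reduction of $\epsilon_\kappa$. Hence $u(\lambda/\widehat\kappa)\equiv u(\mu/\kappa)\pmod p$.
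\end{proof}

\begin{prop}\label{P;upper}
The module $S^\lambda$ is relatively $\sym{\vv(\lambda)}$-projective, over $\O$ and hence over $\F$.
\end{prop}
\begin{proof}
We allow two ways of cutting a skew diagram $\theta$ into skew diagrams $\theta'$ and $\theta''$.
\begin{enumerate}
\item[(I)] Both $\theta'$ and $\theta''$ are unions of components of $\theta$.
\item[(II)] We have $\theta=\tau/\sigma$, $\theta'=\nu/\sigma$ and $\theta''=\tau/\nu$, where each of the partitions $\sigma\subseteq\nu\subseteq\tau$ is detachable from the later ones.
\end{enumerate}
In both cases $S^{\theta'}\boxtimes S^{\theta''}$ is a summand of the restriction of $S^\theta$, by (P1). The number $\delta(\theta')\delta(\theta'')/\delta(\theta)$ equals $1$ in (I) and $u(\nu/\sigma)u(\tau/\nu)/u(\tau/\sigma)$ in (II). So it is a unit.

We show by induction on $|\lambda|$ that $\lambda$ can be cut into pieces whose sizes are the parts of $\vv(\lambda)$. The empty partition is detachable from every partition. So by Lemma \ref{L;detach} (i), we can cut $\lambda$ into $\rho$ and the components of $\lambda/\rho$.

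Removing all removable nodes of one residue from $\rho$ gives a $p$-core $\rho^-$. The numbers $\delta(\rho)$ and $\delta(\rho^-)$ are units, and $\delta(\rho/\rho^-)=1$. So $\rho^-$ is detachable from $\rho$. Repeating this, we cut $\rho$ into single nodes.

Let $\theta$ be a uniform component and $\mu=q(\theta)$. Each node of $\mu$ corresponds to a ribbon of $\theta$. Cut $\mu$ by the induction hypothesis, and make the corresponding cuts in $\theta$. Cuts of type (I) remain of type (I), since gaps between contents remain gaps. Cuts of type (II) remain of type (II), by Lemma \ref{L;detach} (ii) applied to the subpartitions of $\mu$. The sizes of the pieces are multiplied by $p$. This completes the induction.

Let $\theta_1,\ldots,\theta_s$ be the pieces. There is an idempotent $\sym{\vv(\lambda)}$-endomorphism of $S^\lambda$ with image $S^{\theta_1}\boxtimes\cdots\boxtimes S^{\theta_s}$. Its relative trace to $\sym n$ is the scalar $\delta(\theta_1)\cdots\delta(\theta_s)/\delta(\lambda)$, which is a unit. Now apply Higman's criterion.
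\end{proof}

\section{Proofs of Theorems \ref{T;A}, \ref{T;B} and \ref{T;C}}
We return to the field $\F$ and the notation of Section 5, and assume that $w>0$. Let $P\cong C_p^w$ be a Sylow $p$-subgroup of $B$. Two lemmas control the part of a vertex that lies in $B$.

\begin{lem}\label{L;Tate}
Let $U=\epsilon S^\theta$ be an indecomposable summand of $S^\theta{\downarrow_B}$ with $\epsilon M\neq0$. If its vertices have order $p^{w-c}$, then $\epsilon M$ is non-zero in at least $c(p-1)+1$ degrees.
\end{lem}
\begin{proof}
Let $g\in P$ be a product of $w$ disjoint $p$-cycles. For the moment let $\epsilon\in\E$ be any idempotent. By (P3), it cuts out a summand of $\nabla_\theta(V_1\oplus\cdots\oplus V_w)$ in degree $(p,\ldots,p)$. Take the multilinear part of a minimal injective resolution of this summand. In degree $p$, the injective hull of $V^{(1)}$ has trivial multilinear part. All other indecomposable injectives have projective multilinear part, because all other partitions of $p$ are $p$-restricted.

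We obtain a finite resolution of $\epsilon S^\theta$. Its $i$th term is the sum of $\dim\epsilon M^i$ trivial modules and of modules that are free over $\langle g\rangle$. Dimension shifting now filters the $\F P$-module $\widehat H^0(\langle g\rangle,\epsilon S^\theta)$ so that $P$ acts trivially on the $i$th section, and this section has dimension at most $\dim\epsilon M^i$.

On the other hand, $S^\theta$ lifts to a $\mathbb Z_p$-lattice. Suppose that its restriction to $\langle g\rangle$ has $a$ indecomposable summands of rank $1$ and $b$ of rank $p-1$; the others are free. The Murnaghan--Nakayama rule gives
\[\dim\widehat H^0(\langle g\rangle,S^\theta)=a+b\geq|a-b|=|\chi^\theta(g)|=\dim M.\]
So all the bounds above are attained. In particular, $H=\widehat H^0(\langle g\rangle,U)$ is non-zero.

By Mackey's formula and Green's indecomposability theorem, $U{\downarrow_P}$ is a sum of modules induced from subgroups of index at least $p^c$. If such a subgroup does not contain $g$, the summand contributes nothing to $H$. If it does, the contribution is induced from the same subgroup. Hence $H$ has Loewy length at least $c(p-1)+1$, and the lemma follows.
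\end{proof}

\begin{lem}\label{L;cycle}
Every vertex of $S^\lambda$ contains a $p$-cycle.
\end{lem}
\begin{proof}
Suppose not. Then $S^\lambda$ is free over the group generated by a $p$-cycle $g$. So the class function $x\mapsto\chi^\lambda(gx)$ of $\sym{n-p}$ vanishes on all $p$-regular elements. Its Frobenius characteristic $\psi$ therefore lies in the ideal generated by the power sums of degree divisible by $p$.

Define a linear map $\Phi$ from the symmetric functions to $\mathbb Q[x_1,\ldots,x_p]$ as follows. If $\nu$ has $p$-core $\rho$ and $p$-quotient $(\nu^1,\ldots,\nu^p)$, put
\[\Phi(s_\nu)=(-1)^{d(\nu/\rho)}\prod_r\delta(\nu^r)\,x_r^{|\nu^r|}.\]
Otherwise put $\Phi(s_\nu)=0$. By the Murnaghan--Nakayama rule, multiplication by the power sum of degree $pk$ acts on $p$-quotients as the sum of the multiplications by the power sum of degree $k$ in the $p$ components. Under $\Phi$ it becomes multiplication by $x_1+\cdots+x_p$ if $k=1$, and zero if $k>1$. The same rule gives $\Phi(\psi)=\sum_r\partial\Phi(s_\lambda)/\partial x_r$.

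Hence $\sum_r|\lambda^r|/x_r$ vanishes identically on the hyperplane $x_1+\cdots+x_p=0$. As $p\geq3$, no two coordinates are proportional on this hyperplane. So all $\lambda^r$ are empty, contrary to $w>0$.
\end{proof}

Write $Q_\lambda$ for a vertex of $S^\lambda$.

\begin{prop}\label{P;lower}
Let $\theta=\lambda/\rho$ be connected.
\begin{enumerate}
\item[(i)] If $\theta$ is uniform and $\mu=q(\theta)$, then $|Q_\lambda|\geq p^w|Q_\mu|$.
\item[(ii)] If $\theta$ is non-uniform, then $|Q_\lambda|\geq|\sym{pw}|_p$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $H=\sym p\wr\sym w$. By Mackey's formula, the identity of $S^\theta$ is a sum of relative traces $\Tr_{Q_j}^H(\phi_j)$, where each $Q_j\leq H$ is contained in a vertex of $S^\lambda$. Let $\overline Q_j$ be the image of $Q_j$ in $\sym w$, and put $\psi_j=\Tr_{Q_j}^{Q_jB}(\phi_j)=\Tr_{Q_j\cap B}^B(\phi_j)$. Then, in $\E$,
\begin{equation}\label{E;one}
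1=\sum_j\Tr_{\overline Q_j}^{\sym w}(\psi_j).
\end{equation}

(i) Each term of \eqref{E;one} acts on $M=S^\mu$ as a scalar. Choose $j$ for which the scalar is non-zero. By Higman's criterion, $|\overline Q_j|\geq|Q_\mu|$. The radical of the image of $\E$ in $\End_\F(M)$ is $\sym w$-stable, so it does not contain the image of $\psi_j$. Hence $\psi_j$ is non-zero on some composition factor of $M$. The corresponding summand $U$ of $S^\theta{\downarrow_B}$ is relatively $(Q_j\cap B)$-projective. Since $M$ lies in a single degree, Lemma \ref{L;Tate} gives $|Q_j\cap B|=p^w$. This proves (i).

(ii) Let $L$ be as in Proposition \ref{P;linked}, and let $U$ be the corresponding summand of $S^\theta{\downarrow_B}$. Let $D\leq P$ be a vertex of $U$, of index $p^c$. We first show that $c\leq1$.

The spins have one parity and lie between $0$ and $w(p-1)$. So $c\leq w/2$ by Lemma \ref{L;Tate}. If equality holds, then $\theta$ can be tiled by horizontal ribbons and also by vertical ribbons. The number of its nodes with given row and column indices modulo $p$ is then independent of these indices, so $p\mid w$. In particular, equality is impossible for $w=4$. Thus $c\geq2$ would imply $c\leq w-3$.

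Identify $P$ with $\mathbb F_p^w$. The annihilator $D^\perp$ has dimension $c$. The isomorphism class of $U$ is $\sym w$-stable, and $N_B(P)$ controls fusion in the abelian group $P$. So every permutation of the coordinates preserves $D^\perp$ after composition with a diagonal matrix. Hence any $c$ coordinates are independent on $D^\perp$. Any $c+1$ of them satisfy a relation that is unique up to a scalar and has no zero coefficient.

Suppose that $2\leq c\leq w-3$. Take a monomial matrix that lies over $(1,2)$ and preserves $D^\perp$. It preserves the relations among the coordinates $3,\ldots,w$, so it multiplies all these coordinates by one scalar. They determine an element of $D^\perp$, so the matrix acts on $D^\perp$ as that scalar. The first two coordinates are then proportional on $D^\perp$, a contradiction. So $c\leq1$. If $c=1$, then $D^\perp$ is spanned by a vector with no zero entry, and $D$ contains no $p$-cycle.

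On $L$, equation \eqref{E;one} reads $1=\sum_j|\sym w:\overline Q_j|\,\psi_j$. So there is a $j$ such that $\overline Q_j$ is a Sylow $p$-subgroup of $\sym w$ and $\psi_jL\neq0$. Then $Q_j\cap B$ contains a vertex of $U$, and $|Q_j|\geq|\sym{pw}|_p/p^c$. If (ii) were false, then $c=1$, the group $Q_j$ would be a vertex of $S^\lambda$, and $Q_j\cap B$ would be a vertex of $U$. All $p$-cycles of $H$ lie in $B$, so $Q_j$ would contain no $p$-cycle. This contradicts Lemma \ref{L;cycle}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T;A}]
By Proposition \ref{P;upper}, it suffices to show that $|Q_\lambda|\geq|\sym{\vv(\lambda)}|_p$. We use induction on $n$. Let $\theta_1,\ldots,\theta_s$ be the components of $\lambda/\rho$, and put $\lambda^i=\rho\cup\theta_i$. By Lemma \ref{L;detach} (i), $S^{\lambda^i}$ is a summand of the module induced from $S^\rho\boxtimes S^{\theta_i}$. As $S^\rho$ is projective, $S^{\theta_i}$ has a summand with a vertex of order at least $|Q_{\lambda^i}|$. The module $S^{\theta_1}\boxtimes\cdots\boxtimes S^{\theta_s}$ is a summand of a restriction of $S^\lambda$. Hence
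\[|Q_\lambda|\geq\prod_i|Q_{\lambda^i}|.\]
If $\theta_i$ is non-uniform, then $|Q_{\lambda^i}|\geq|\sym{|\theta_i|}|_p$ by Proposition \ref{P;lower} (ii). If it is uniform and $\mu=q(\theta_i)$, then Proposition \ref{P;lower} (i) and the induction hypothesis give
\[|Q_{\lambda^i}|\geq p^{|\mu|}|\sym{\vv(\mu)}|_p=|\sym{p\vv(\mu)}|_p.\]
The product of these bounds is $|\sym{\vv(\lambda)}|_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T;B}]
The diagram of $\lambda$ is connected. So $\vv(\lambda)=(n)$ if it is non-uniform or if $n=p$. Let it be uniform, with $n>p$. As the $p$-core is empty, the nodes of positive content in the quotient have leg length $0$, and those of negative content have leg length $p-1$. So $\lambda$ is $(n)$ or $(1^n)$, and $S^\lambda$ is one-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T;C}]
The Sylow $p$-subgroups of $\sym{\vv(\lambda)}$ are abelian if and only if all parts of $\vv(\lambda)$ are less than $p^2$. For a non-uniform component $\theta$, this means that $|\theta|<p^2$. For a uniform component, it means that all parts of $\vv(q(\theta))$ are less than $p$. That happens exactly when $q(\theta)$ is a $p$-core, which is automatic if $|\theta|<p^2$.
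\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} K. Akin and D. A. Buchsbaum, Characteristic-free representation theory of the general linear group, Adv. Math. 58 (1985), 149--200.
\bibitem{ABW} K. Akin, D. A. Buchsbaum and J. Weyman, Schur functors and Schur complexes, Adv. Math. 44 (1982), 207--278.
\bibitem{Ch} M. Cha\l upnik, Extensions of Weyl and Schur functors, Homology Homotopy Appl. 11 (2009), 27--48.
\bibitem{DL} S. Danz and K. J. Lim, Signed Young modules and simple Specht modules, arXiv:1504.02823.
\bibitem{Donkin} S. Donkin, Symmetric and exterior powers, linear source modules and representations of Schur superalgebras, Proc. London Math. Soc. 83 (2001), 647--680.
\bibitem{FS} E. M. Friedlander and A. Suslin, Cohomology of finite group schemes over a field, Invent. Math. 127 (1997), 209--270.
\bibitem{Gi} E. Giannelli, A new lower bound on the vertices of Specht modules for the symmetric groups, arXiv:1403.1242.
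\bibitem{GLW} E. Giannelli, K. J. Lim and M. Wildon, Sylow subgroups of symmetric and alternating groups and the vertex of $S^{(kp-p,1^p)}$ in characteristic $p$, arXiv:1411.3502.
\bibitem{Grabmeier} J. Grabmeier, Unzerlegbare Moduln mit trivialer Youngquelle und Darstellungstheorie der Schuralgebra, Bayreuth. Math. Schr. 20 (1985), 9--152.
\bibitem{Green} J. A. Green, On the indecomposable representations of a finite group, Math. Z. 70 (1959), 430--445.
\bibitem{Gu} T. H. Gulliksen, A change of ring theorem with applications to Poincar\'e series and intersection multiplicity, Math. Scand. 34 (1974), 167--183.
\bibitem{James} G. D. James, The Representation Theory of the Symmetric Groups, Lecture Notes in Math. 682, Springer, 1978.
\bibitem{JK} G. D. James and A. Kerber, The Representation Theory of the Symmetric Group, Addison-Wesley, 1981.
\bibitem{Jantzen} J. C. Jantzen, Representations of Algebraic Groups, second edition, Amer. Math. Soc., 2003.
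\bibitem{Jiang} Y. Jiang, On some trivial source Specht modules, arXiv:1812.07882.
\bibitem{Ku} B. K\"ulshammer, Some indecomposable modules and their vertices, J. Pure Appl. Algebra 86 (1993), 65--73.
\bibitem{LLT} A. Lascoux, B. Leclerc and J.-Y. Thibon, Ribbon tableaux, Hall--Littlewood functions, quantum affine algebras, and unipotent varieties, J. Math. Phys. 38 (1997), 1041--1068.
\bibitem{Lim} K. J. Lim, Specht modules with abelian vertices, arXiv:1102.2484.
\bibitem{MP} G. M. Murphy and M. H. Peel, Vertices of Specht modules, J. Algebra 86 (1984), 85--97.
\bibitem{Th} J. Th\'evenaz, $G$-Algebras and Modular Representation Theory, Oxford University Press, 1995.
\bibitem{W1} M. Wildon, Two theorems on the vertices of Specht modules, Arch. Math. 81 (2003), 505--511.
\bibitem{W2} M. Wildon, Vertices of Specht modules and blocks of the symmetric group, J. Algebra 323 (2010), 2243--2256.
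\end{thebibliography}

\end{document}
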